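# Artin approximation and jet determination for CR maps, and a counterexample to algebraic equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every formal map from a real-analytic CR manifold of finite type into an arbitrary real-analytic set arises from a convergent family of such maps by a formal substitution of the parameters. This proves the CR Artin approximation conjecture. The same method gives uniform finite jet determination for maps into real-analytic sets without complex curves, in any codimension. We also construct two real-algebraic generic submanifolds of $\mathbb C^7$ that are biholomorphically but not algebraically equivalent.

## 1. Results

Let $M\subset\mathbb C^N$ be a real-analytic CR submanifold. It is of *finite type* (equivalently, minimal) at $p$ if its CR vector fields, their conjugates and their iterated brackets span $\mathbb CT_pM$.

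A *formal map* $H:(\mathbb C^N,p)\to\mathbb C^{N'}$ is a tuple of formal power series in $Z-p$. For $\rho$ real-analytic near $(p,H(p))$, the statement "$\rho(Z,\bar Z,H,\bar H)=0$ on $M$" means a formal identity in real-analytic coordinates on $M$. The map $H$ *sends $M$ into* a real-analytic set $M'$ if this holds for every germ $\rho$ vanishing on $M'$.

### Approximation

The CR form of Artin's theorem [A] asks whether a formal map sending $M$ into $M'$ can be approximated to any order by convergent ones. This fails in general at CR singular points [MW] and at points of infinite type [KS]. At points of finite type, it was known in the following cases:

- $M$ and $M'$ are generic submanifolds and $H$ is not totally degenerate (Baouendi–Mir–Rothschild [BMR]).
- $M$ and $M'$ are hypersurfaces of equal dimension and $H$ has nonzero Jacobian (Sunyé [S1]).
- $M'$ is real-algebraic (Meylan–Mir–Zaitsev [MMZ]; see [M3] for partially algebraic equations).
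- $M$ is generic and $H$ does not send $M$ into the set of points of $M'$ that lie on complex curves in $M'$. Then $H$ itself converges (Lamel–Mir [LM1]).

The general finite type case is Conjecture 2.4 of [Rot]; see also the survey [M2]. We prove a stronger statement.

**Theorem A.** *Let $M\subset\mathbb C^N$ be a real-analytic CR submanifold of finite type at $p$, and let $H:(\mathbb C^N,p)\to\mathbb C^{N'}$ be a formal map. There are a holomorphic germ $\Phi(Z,t)$ at $(p,0)\in\mathbb C^N\times\mathbb C^k$ and a formal map $h:(\mathbb C^N,p)\to(\mathbb C^k,0)$ such that*
$$H(Z)=\Phi(Z,h(Z))$$
*and the following holds. Whenever $\rho$ is real-analytic and $\rho(Z,\bar Z,H,\bar H)=0$ on $M$, we have*
$$\rho\big(Z,\bar Z,\Phi(Z,t),\overline{\Phi(Z,t)}\big)=0\quad\text{for all }(Z,t)\in M\times\mathbb C^k\text{ near }(p,0).$$

Replacing $h$ by a Taylor polynomial proves the conjecture.

**Corollary A1.** *If $H$ sends $M$ into a real-analytic set $M'$, then for every $\kappa$ some holomorphic germ sends $M$ into $M'$ and agrees with $H$ to order $\kappa$ at $p$.*

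In particular, a $C^\infty$ CR map can be approximated to any order by real-analytic CR maps at every point of finite type. This was known on a dense open set [S2]. We also obtain an exact convergence criterion.

**Corollary A2.** *Let $M$ be generic and of finite type at $p$. All formal maps $(M,p)\to(M',p')$ converge if and only if every holomorphic germ $(M\times\mathbb C,(p,0))\to(M',p')$ is independent of the second variable.*

### Finite jet determination

Finite maps between generic submanifolds of equal dimension were treated in [BMR]. For arbitrary maps in arbitrary codimension, finite jet determination is known when the target is a sphere (Mir–Zaitsev [MZ]). More generally, it is known when the target is a Nash set and the maps do not send $M$ into its points of infinite D'Angelo type (Lamel–Mir–Rond [LMR]). See [LM2] for a survey. For targets without complex curves, we remove the algebraicity hypothesis.

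**Theorem B.** *Let $M\subset\mathbb C^N$ be a generic real-analytic submanifold, $M'\subset\mathbb C^{N'}$ a real-analytic set, and $K\subset M$, $K'\subset M'$ compact sets. Assume that $M$ is of finite type along $K$ and that no complex curve in $M'$ meets $K'$. Then there is an integer $\ell$ with the following property. For every $q\in K$, two formal or holomorphic maps $(M,q)\to M'$ that send $q$ into $K'$ and have the same $\ell$-jet at $q$ are equal.*

To my knowledge this is new even for strongly pseudoconvex hypersurfaces.

### Algebraic equivalence

A holomorphic germ is *algebraic* if its components are algebraic over the field of rational functions. It was asked in [BER1], and conjectured in [BMR, §15], that biholomorphically equivalent germs of real-algebraic submanifolds are algebraically equivalent. The case of generic submanifolds of higher codimension was singled out there as open.

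The conjecture holds for hypersurfaces and for connected generic submanifolds that are somewhere of finite type [BMR]. It also holds when the CR orbits have constant dimension (Mir [M1]). A recent preprint of Rond [Ron] gives a counterexample among surfaces with a CR singularity. We settle the CR case.

**Theorem C.** *There are two germs of real-algebraic generic submanifolds of $\mathbb C^7$, of CR dimension one, that are biholomorphically but not algebraically equivalent.*

### Method

Let $\delta$ be the universal derivation of formal power series that kills convergent series and obeys the holomorphic chain rule. Applying it to $\rho(H,\bar H)=0$ gives
$$\rho_Y\,\delta H+\rho_{\bar Y}\,\delta\bar H=0.$$
We show that finite type forces the two terms to vanish separately (Proposition 3). Iterating this gives Theorem A. The same argument in an ultraproduct gives Theorem B.

Measuring analytic dependence by derivations goes back to Ax and Wilkie; see [W]. The use of ultraproducts in approximation problems comes from [BDLD]. Lemma 2 is a relative of the Eakin–Harris theorem [EH], and the rank $r$ of §4 is akin to the divergence rank of [LM1]. The example in §6 is modelled on the counterexamples to Hilbert's fourteenth problem of Roberts [Rob] and Daigle–Freudenburg [DF].

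## 2. Preliminaries

**Płoski's theorem [P].** *Let $f$ be a finite tuple in $\mathbb C[[Z]]$. There are a convergent tuple $\Psi(Z,t)$ and a formal tuple $h(Z)$, with $h(0)=0$, such that $f=\Psi(Z,h(Z))$ and $\Theta(Z,\Psi(Z,t))\equiv0$ for every holomorphic germ $\Theta$ at $(0,f(0))$ with $\Theta(Z,f(Z))=0$.*

The theorem is usually stated for finitely many $\Theta$. Apply that version to generators of the ideal of all such $\Theta$.

**Segre chains.** Let $M\subset\mathbb C^N$ be generic and real-analytic, of codimension $d$, with $0\in M$. Its complexification is a complex submanifold $\mathcal M\subset X_0\times X_1$ near the origin, where $X_0=\mathbb C^N_Z$ and $X_1=\mathbb C^N_\zeta$. Both projections $\pi_j:\mathcal M\to X_j$ are submersions, and the conjugation $(Z,\zeta)\mapsto(\bar\zeta,\bar Z)$ exchanges their roles. Formal or convergent identities on $M$ are equivalent to their complexifications on $\mathcal M$.

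A *chain* of length $l$ is a tuple $(x_0,\dots,x_l)$, with $x_j\in X_{j\bmod2}$, in which each consecutive pair, suitably ordered, lies in $\mathcal M$. Chains of length $l$ form a complex manifold $\mathcal C_l$, an iterated fibre product. The maps
$$e_j:\mathcal C_l\to X_{j\bmod 2},\qquad \phi_j:\mathcal C_l\to\mathcal M,$$
which select $x_j$ and the pair formed by $x_j,x_{j+1}$ respectively, are submersions.

Put $m=d+1$, $\mathcal C=\mathcal C_{2m}$ and $e=e_{2m}$. For $q\in M$, let $c_q=(q,\bar q,\dots,q)$ and $T_q=e_0^{-1}(q)\subset\mathcal C$. Let $\Sigma_q\subset T_q$ be the submanifold of palindromes, defined by $x_j=x_{2m-j}$. Thus $e=q$ on $\Sigma_q$. The next lemma is due to Baouendi, Ebenfelt and Rothschild.

**Lemma 1.** *If $M$ is of finite type at $q$, then $e|_{T_q}$ is a submersion at all points of $\Sigma_q$ near $c_q$ outside a proper analytic subset.*

*Proof.* By [BER2, Theorem 1.1], $e_m$ has generic rank $N$ on the chains of length $m$ starting at $q$. At a chain $c$ where this rank is attained, $(e_0,e_m):\mathcal C_m\to\mathbb C^{2N}$ is a submersion. Form the palindrome consisting of $c$ and its reverse. Keeping its first half fixed and varying its second half, we can move the endpoint in any direction. ∎

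## 3. Independence of divergence

### The module $\Omega$

For a germ of a complex manifold $(X,0)$ with coordinates $x$, put $R_X=\mathbb C[[x]]$. Let $\Omega_X$ be the $R_X$-module generated by symbols $\delta f$, for $f\in R_X$, subject to the relations
$$\delta x_i=0, \tag{1}$$
$$\sum_i\partial_i\Theta(f)\,\delta f_i=0\quad\text{whenever }\Theta(f)=0. \tag{2}$$
Here $f=(f_i)$ is a finite tuple and $\Theta$ is holomorphic near $f(0)$.

Relation (2) gives the chain rule $\delta(\Theta(f))=\sum\partial_i\Theta(f)\delta f_i$. Hence $\delta$ is a derivation that kills all convergent series, and $\Omega_X$ does not depend on the coordinates. We need three further properties.

*Pullback.* A holomorphic germ $\phi:(T,0)\to(X,0)$ induces a semilinear map
$$\phi^*:\Omega_X\to\Omega_T,\qquad a\,\delta f\mapsto(a\circ\phi)\,\delta(f\circ\phi).$$
This construction is functorial, and $\phi^*=0$ if $\phi$ is constant.

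*Differentiation.* A holomorphic vector field $L$ acts on $\Omega_X$ by
$$L(a\,\delta f)=(La)\,\delta f+a\,\delta(Lf).$$
This respects (1) because $Lx_i$ converges. It sends (2) to the relation (2) attached to the identity $\sum\partial_i\Theta(f)Lf_i=0$ for the tuple $(f,Lf)$. So the action is well defined.

*Certificates.* Suppose $\sum a_i\delta g_i=0$. In the free module on the symbols, this sum is a finite linear combination of relations (1) and (2). List in a tuple $F$, without repetition, all series occurring in that expression, including the multipliers and the $x_i,a_i,g_i$. The equations $\Theta(f)=0$ that were used, together with the equations comparing the coefficient of each symbol, form a finite system $E(F)=0$, with $E$ holomorphic near $F(0)$. We call this system a *certificate*.

Let $F'$ be another formal solution of $E=0$, in any variables, with $F'(0)$ close to $F(0)$. If the entries of $F'$ corresponding to the $x_i$ are killed by $\delta$, then the same linear combination proves $\sum a_i'\delta g_i'=0$ for the corresponding entries of $F'$.

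### An injectivity lemma

**Lemma 2.** *Let $v:(T,0)\to(X,0)$ be holomorphic, and let $(s,u)$ be coordinates on $T$. Suppose that $v(s,0)\equiv0$ and that $v_u(s,0)$ has generic rank $\dim X$. Then $v^*:\Omega_X\to\Omega_T$ is injective.*

*Proof.* Let $\omega=\sum a_i\delta g_i$ satisfy $v^*\omega=0$. Take a certificate $E(F)=0$ for this identity and write $F=\sum_\alpha F_\alpha(s)u^\alpha$. We shall specialize $s$ to a point, although the $F_\alpha$ may diverge.

Call the entries $s_j$, $u_j$, $a_i\circ v$, $g_i\circ v$ of $F$ *distinguished*. Since $v(s,0)=0$, each $u$-coefficient of a distinguished entry is a polynomial in $s$ and the $u$-derivatives of $v$ at $u=0$. All these coefficients are therefore holomorphic on a common neighbourhood of $s=0$. Let $\beta(s)\not\equiv0$ be a minor of $v_u(s,0)$ of size $\dim X$.

On holomorphic germs at $o=(0,F(0))$, consider the homomorphism
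$$\varphi:P(s,y)\longmapsto P(s,F_0(s))\in\mathbb C[[s]].$$
Its kernel is prime, so by the Nullstellensatz it is the ideal of an irreducible analytic germ $V$.

Let $B$ be the $\mathbb Q$-algebra generated by the coordinates $s,y$, the function $\beta(s)$, the $u$-coefficients of the distinguished entries, and the components of $E(y)$ with all their derivatives. It is a countable algebra of functions holomorphic on one neighbourhood of $o$. Represent $V$ by a small irreducible analytic set inside that neighbourhood.

An element of $B\cap\ker\varphi$ vanishes on $V$. Every other element of $B$ has a nowhere dense zero set in $V$. By Baire's theorem there is a point $(s_0,y_0)\in V$, arbitrarily close to $o$, at which exactly the elements of $B\cap\ker\varphi$ vanish. In particular $\beta(s_0)\ne0$, and
$$\iota:\varphi(B)\to\mathbb C,\qquad\varphi(P)\mapsto P(s_0,y_0),$$
is an injective ring homomorphism.

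The field $\mathbb C$ is algebraically closed and has uncountable transcendence degree over $\mathbb Q$. Hence $\iota$ extends to the countable domain generated by $\varphi(B)$ and the entries of all the $F_\alpha$. Put
$$F'(u)=\sum_\alpha\iota(F_\alpha)u^\alpha,$$
so that $F'(0)=y_0$.

Each $u$-coefficient of $E(F)$ is a universal polynomial, with rational coefficients, in the entries of the $(\partial^\gamma E)(F_0)$ and of the $F_\alpha$ with $\alpha\ne0$. The map $\iota$ sends it to the corresponding coefficient of $E(F')$. Thus $E(F')=0$.

The distinguished entries of $F'$ are the components of $s_0$ and $u$, and the series $a_i\circ v_0$ and $g_i\circ v_0$, where $v_0=v(s_0,\cdot)$. The certificate therefore gives $v_0^*\omega=0$. Since $v_0(0)=0$ and $v_0$ is a submersion at $0$, it has a holomorphic right inverse $\sigma$. Hence $\omega=\sigma^*v_0^*\omega=0$. ∎

### The key proposition

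Write $R_j$ and $\Omega_j$ for $R_{X_j}$ and $\Omega_{X_j}$. Let $A_j\subset\Omega_{\mathcal M}$ be the submodule generated by $\pi_j^*\Omega_j$.

**Proposition 3.** *Let $M$ be generic and of finite type at $0$. Suppose that $\omega_1,\dots,\omega_n\in\Omega_0$ are linearly independent over $R_0$, that $a_i\in R_{\mathcal M}$, and that $\sum a_i\pi_0^*\omega_i\in A_1$. Then all $a_i$ vanish.*

*Proof.* Set
$$W=A_0\cap A_1,\qquad W_j=\{\omega\in\Omega_j:\pi_j^*\omega\in W\}.$$

*Step 1: $W$ is stable under differentiation.* If $L$ is a holomorphic vector field on $\mathcal M$ and $g\in R_1$, then
$$L\,\delta(g(\zeta))=\sum_i(L\zeta_i)\,\delta(g_{\zeta_i}(\zeta)),$$
because the $L\zeta_i$ converge. So $L$ preserves $A_1$. In the same way it preserves $A_0$, and hence $W$.

*Step 2: $W$ is generated by $\pi_0^*W_0$, and also by $\pi_1^*W_1$.* Choose coordinates $(Z,y)$ on $\mathcal M$. For arbitrary $\omega_1,\dots,\omega_n\in\Omega_0$, put
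$$\mathcal N=\Big\{b\in R_{\mathcal M}^n:\ \sum b_i\pi_0^*\omega_i\in W\Big\}.$$
This submodule is stable under each $\partial_{y_j}$, by Step 1 and because $\partial_{y_j}\pi_0^*\omega_i=0$.

By Krull's theorem, every submodule of $R_{\mathcal M}^n$ is closed in the topology of the maximal ideal. For $b\in\mathcal N$ we therefore have
$$b(Z,0)=\sum_\alpha\frac{(-y)^\alpha}{\alpha!}\,\partial_y^\alpha b\in\mathcal N.$$
Applying this to the derivatives of $b=\sum b_\alpha(Z)y^\alpha$ shows that every $b_\alpha$ lies in $\mathcal N$. In other words,
$$\sum_i b_{\alpha,i}\,\omega_i\in W_0\quad\text{for all }\alpha. \tag{3}$$
The submodule generated by the $b_\alpha$ is closed, so it contains $b$. Thus $\pi_0^*W_0$ generates $W$. The other assertion is symmetric.

*Step 3: $W_0=0$.* Restrict the maps $e_j$ and $\phi_j$ to $T_0$. By Step 2,
$$e_j^*W_{j\bmod2}=0\iff\phi_j^*W=0\iff e_{j+1}^*W_{(j+1)\bmod2}=0.$$
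The map $e_0$ is constant on $T_0$, so $e_0^*=0$. By induction $e^*W_0=0$. Choose coordinates $(s,u)$ on $T_0$ with $\Sigma_0=\{u=0\}$. Lemmas 1 and 2 show that $e^*$ is injective, so $W_0=0$.

Finally, apply (3) to $b=a$. Since the $\omega_i$ are independent, all $y$-coefficients of $a$ vanish. ∎

## 4. Proof of Theorem A

We may assume $p=0$ and $H(0)=0$.

We may also assume that $M$ is generic. Indeed, in suitable coordinates $Z=(Z',Z'')$, the manifold $M$ is a generic submanifold of $\{Z''=0\}$. Write $H=H(Z',0)+\sum Z''_jH^j(Z)$. Given $\Phi$ for $H(Z',0)$, add to it $\sum Z_j''(H^j(0)+t^j)$, and substitute $H^j-H^j(0)$ for the new parameters $t^j$.

A *chart* of $H$ is a pair $(\Phi,h)$ with $\Phi(Z,t)$ convergent, $h$ formal, $h(0)=0$ and $H=\Phi(Z,h(Z))$. Charts exist: take $\Phi=t$ and $h=H$. Fix a chart for which the generic rank $r$ of $\Phi_t$ is as small as possible. We show that it satisfies the theorem.

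**Lemma 4.** *After renumbering, $\Delta=\det(\partial\Phi_i/\partial t_j)_{i,j\le r}$ satisfies $\Delta(Z,h(Z))\ne0$, and $\delta H_1,\dots,\delta H_r$ are linearly independent over $R_0$.*

*Proof.* First let $(\Phi,h)$ be any chart. Let $f$ be a finite tuple containing the entries of $Z$, $h$ and $H$, and write $f=\Psi(Z,h')$ by Płoski's theorem, with parameters $t'$. Let $\eta(Z,t')$ be the part of $\Psi$ corresponding to $h$.

Because $\Psi$ preserves convergent relations, its parts corresponding to $Z$ and $H$ are $Z$ and $\Phi'=\Phi(Z,\eta)$. Thus $(\Phi',h')$ is a chart, and
$$\Phi'_{t'}=\Phi_t(Z,\eta)\,\eta_{t'}. \tag{4}$$
Every minor of $\Phi_t$ that vanishes at $t=h$ also vanishes at $t=\eta$. Taking ranks over fraction fields, we get $r\le\operatorname{rk}\Phi'_{t'}\le\operatorname{rk}\Phi_t(Z,h)$. So
$$\operatorname{rk}\Phi_t(Z,h)\ge r\quad\text{for every chart}. \tag{5}$$
For our fixed chart equality holds, which gives $\Delta$.

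Now suppose $\sum_{i\le r}a_i\delta H_i=0$. Apply the construction to the fixed chart, including in $f$ all series in a certificate for this identity. The assignment
$$\delta f_\mu\longmapsto\partial_{t'}\Psi_\mu(Z,h')$$
respects the relations (1) and (2) that the certificate uses. Hence $\sum_{i\le r}a_i\,\partial_{t'}\Phi'_i(Z,h')=0$.

By (4), the first $r$ rows of $\Phi'_{t'}(Z,h')$ span its row space. By (5), that space has dimension at least $r$. These rows are therefore independent, and all $a_i$ vanish. ∎

**Lemma 5.** *Let $G(\zeta)$ be a formal tuple with $G(0)=0$, and let $P(Z,\zeta,Y,Y')$ be convergent. If $P(Z,\zeta,H(Z),G(\zeta))=0$ on $\mathcal M$, then $P(Z,\zeta,\Phi(Z,t),G(\zeta))=0$ in $R_{\mathcal M}[[t]]$.*

*Proof.* Let $\mathcal B$ be the ring of holomorphic germs in $(Z,\zeta)\in\mathcal M$, $t$ and $Y'$, with $\Delta$ inverted. By Lemma 4, substituting $t=h(Z)$ and $Y'=G(\zeta)$ defines a homomorphism $Q\mapsto Q^\circ$ from $\mathcal B$ to the fraction field of $R_{\mathcal M}$.

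Call $Q\in\mathcal B$ *basic* if
$$d_tQ=\sum_{i\le r}Q_i\,d_t\Phi_i\quad\text{with }Q_i\in\mathcal B.$$
Since $\Delta$ is invertible, this is equivalent to $d_tQ\wedge d_t\Phi_1\wedge\dots\wedge d_t\Phi_r=0$. All components of $\Phi$ are basic, because $\Phi_t$ has rank $r$. Hence $P(Z,\zeta,\Phi,Y')$ is basic.

Let $\mathcal S$ be the set of basic $Q$ with $Q^\circ=0$. We claim that $Q\in\mathcal S$ implies $Q_i\in\mathcal S$ for all $i$.

First, $\sum d_tQ_i\wedge d_t\Phi_i=0$. Wedging with all $d_t\Phi_j$ for $j\le r$, $j\ne i$, shows that $Q_i$ is basic.

Next, choose $l$ so that $\Delta^lQ$ and all $\Delta^lQ_i$ are holomorphic. Since $Q^\circ=0$,
$$\big(d_t(\Delta^lQ)\big)^\circ=\sum_{i\le r}(\Delta^lQ_i)^\circ\,(d_t\Phi_i)^\circ.$$
Apply $\delta$ to the identity $(\Delta^lQ)^\circ=0$. The terms involving $\delta G$ lie in $A_1$, and $\delta H_i=\sum_j\partial_{t_j}\Phi_i(Z,h)\,\delta h_j$. We obtain
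$$\sum_{i\le r}(\Delta^lQ_i)^\circ\,\pi_0^*\delta H_i\in A_1.$$
Lemma 4 and Proposition 3 give $Q_i^\circ=0$, which proves the claim.

By the claim, the ideal generated by $\mathcal S$ is stable under every $\partial_{t_j}$. It contains $P(Z,\zeta,\Phi,Y')$. So all $t$-derivatives of $P(Z,\zeta,\Phi(Z,t),G(\zeta))$ vanish at $t=h(Z)$. Taylor's formula at $t=h(Z)$ completes the proof. ∎

Now suppose $\rho(Z,\zeta,H(Z),\bar H(\zeta))=0$ on $\mathcal M$. Expand
$$\rho(Z,\zeta,\Phi(Z,t),Y')=\sum_\alpha P_\alpha(Z,\zeta,Y')\,t^\alpha.$$
Lemma 5 with $G=\bar H$ gives $P_\alpha(Z,\zeta,\bar H(\zeta))=0$ on $\mathcal M$ for every $\alpha$. Each $P_\alpha$ converges, so the complex conjugate of Lemma 5 gives $P_\alpha(Z,\zeta,\bar\Phi(\zeta,\tau))=0$. Hence
$$\rho\big(Z,\zeta,\Phi(Z,t),\bar\Phi(\zeta,\tau)\big)=0\quad\text{on }\mathcal M\times\mathbb C^{2k}\text{ near }0.$$
Setting $\zeta=\bar Z$ and $\tau=\bar t$ proves Theorem A. ∎

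*Proof of Corollary A2.* If some $H$ diverges, the map $\Phi$ of Theorem A depends on $t$. Restricting $t$ to a suitable line gives a one-parameter family that depends on its parameter.

Conversely, suppose that $\Phi(Z,t)$ sends $M\times\mathbb C$ into $M'$ and that some $\Phi_i$ depends on $t$. Take a divergent $h$ with $h(p)=0$. Then $H=\Phi(Z,h)$ sends $M$ into $M'$. If $H$ converged, $h$ would be a formal root of the nonzero convergent series $\Phi_i(Z,t)-H_i(Z)$. Such a series has finitely many formal roots, and by Artin's theorem each can be approximated by convergent roots. So $h$ would converge, a contradiction. ∎

## 5. Proof of Theorem B

### Reduction

Near a point of $K'$, write $M'=\{\rho=0\}$ with $\rho\ge0$ real-analytic. The hypersurface
$$\operatorname{Re}Y_0+\rho(Y,\bar Y)=0$$
contains no complex curve through the corresponding point. Indeed, along such a curve $\rho$ would be harmonic, nonnegative and zero at the centre, hence identically zero.

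By D'Angelo's theorems [D1, D2], a real-analytic hypersurface with no complex curve through a point has uniformly bounded orders of contact with complex curves near that point. We obtain a neighbourhood $U'$ of the given point of $K'$ and an integer $n$ such that:

**(D)** *No holomorphic germ $\gamma$ with $\gamma(0)\in U'$ and $\gamma'(0)\ne0$ satisfies $\rho(\gamma(t),\overline{\gamma(t)})=O(|t|^{n+1})$.*

In particular $M'\cap U'$ contains no complex curves. For the formal maps in Theorem B, the map $\Phi$ of Theorem A is therefore independent of $t$ on $M$, and hence everywhere because $M$ is generic. So these maps converge, as is also known from [LM1].

Suppose the theorem fails. After passing to a subsequence and translating, we have points $q_\nu\to0$ in $K$ and holomorphic germs
$$H_\nu\ne\tilde H_\nu:(M,q_\nu)\to M'$$
with the same $\nu$-jet, where $H_\nu(q_\nu)\to0\in K'$. Take $\rho$, $U'$ and $n$ as above at $0$.

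### The ultraproduct

Fix a nonprincipal ultrafilter on $\mathbb N$. "Almost all" refers to it. Give $X_0$, $X_1$, $\mathcal M$ and $\mathcal C$ the base points $q_\nu$, $\bar q_\nu$, $(q_\nu,\bar q_\nu)$ and $c_{q_\nu}$ respectively. Each carries fixed coordinates $x$ centred at the origin.

In this section $R_X$ denotes the ring of sequences of holomorphic germs at the base points, modulo equality for almost all $\nu$. It is a domain, and its fraction field $\mathbb F_X$ consists of sequences of meromorphic germs. An element of $R_X$ is *small* if its values at the base points tend to $0$ along the ultrafilter. The coordinates are small, and so are the components of $H=(H_\nu)$ and $\tilde H=(\tilde H_\nu)$.

Let $\Omega_X$ now be the $\mathbb F_X$-vector space generated by symbols $\delta f$, for $f\in R_X$, with these relations:

- relation (1);
- $\delta c=0$ for every sequence of constants $c$;
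- relation (2) for every $\Theta\in\mathbb C\{y_1,\dots,y_a\}[y_{a+1},\dots,y_b]$, independent of $\nu$, provided $f_1,\dots,f_a$ are small.

Fixed holomorphic vector fields act on $\Omega_X$, by the same verification as in §3.

Suppose $\sum a_i\delta g_i=0$ with $a_i,g_i\in R_X$. After multiplication by some $b\in R_X\setminus\{0\}$, this sum is an $R_X$-linear combination of finitely many defining relations. Choose connected neighbourhoods $U_\nu$ of the base points on which all germs involved have representatives. Take them so small that these representatives, and the coordinates, vary by less than $1/\nu$. Composition with maps into $U_\nu$ then preserves smallness and all equations of the certificate. We obtain:

**(S)** *Let $\sigma=(\sigma_\nu)$ be a sequence of holomorphic germs at the base points of another manifold, with values in $U_\nu$. If $b\circ\sigma\ne0$ and $\delta(x\circ\sigma)=0$, then $\sum(a_i\circ\sigma)\,\delta(g_i\circ\sigma)=0$.*

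Here $\sigma_\nu$ need not send base point to base point. In particular, pullback by the submersions $\pi_j$, $e_j$ and $\phi_j$ is well defined.

**Lemma 6.** *The pullbacks of a basis of $\Omega_0$ and of a basis of $\Omega_1$ are, taken together, linearly independent in $\Omega_{\mathcal M}$.*

*Proof.* Define $A_j$, $W$, $W_j$ and $\mathcal N$ as in §3, now as vector spaces. As before, $\mathcal N$ is stable under the $\partial_{y_j}$. A $y$-derivative of a vector in its reduced echelon basis lies in $\mathcal N$ and has zero pivot entries, so it vanishes. Thus $\mathcal N$ has a basis with entries in $\mathbb F_{X_0}$.

It follows that $W$ is spanned by $\pi_0^*W_0$, and likewise by $\pi_1^*W_1$. It also follows that the lemma holds once $W_0=W_1=0$. By symmetry we only treat $W_0$.

Let $\omega\in W_0$, with denominators cleared. Passing along the chain shows that $e^*W_0$ and $e_0^*W_0$ span the same subspace of $\Omega_{\mathcal C}$. Hence
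$$b'\,e^*\omega=\sum b_i\,\delta(g_i\circ e_0) \tag{6}$$
with $b',b_i\in R_{\mathcal C}$, $b'\ne0$ and $g_i\in R_0$. Take $b$ and sufficiently small $U_\nu$ as in (S) for this identity.

By Lemma 1 there is $c_\nu\in U_\nu$, with $e(c_\nu)=q_\nu$, at which $(e_0,e)$ is a submersion. Choose a subset $e'$ of the fixed coordinates so that $\mathcal E=(e_0,e',e)$ is locally biholomorphic at $c_\nu$. The same subset works for almost all $\nu$. Using the local inverse at $c_\nu$, define
$$\sigma_\nu(Z)=\mathcal E^{-1}(a_\nu,Z)\quad\text{for }Z\text{ near }q_\nu.$$
Here $a_\nu$ is close to $(e_0,e')(c_\nu)$ and is chosen generically, so that $(bb')\circ\sigma\ne0$.

Apply $\delta$ to $\mathcal E(\sigma)=(a,Z)$. The Jacobian matrix of $\mathcal E$ along $\sigma$ is invertible, so $\delta(x\circ\sigma)=0$. Thus (S) applies to (6). Since $e\circ\sigma_\nu$ is the identity and $e_0\circ\sigma_\nu$ is constant, we get $(b'\circ\sigma)\,\omega=0$. Hence $\omega=0$. ∎

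**Lemma 7.** *$\delta H=\delta\tilde H=0$.*

*Proof.* Suppose $\delta H\ne0$. Choose a linear form $\lambda$ on $\Omega_0$ with $\lambda(\delta H)\ne0$. Then $D=\lambda\circ\delta$ extends to a derivation of $\mathbb F_{X_0}$. Let $\bar D$ be the conjugate derivation of $\mathbb F_{X_1}$.

By Lemma 6, linear forms on $\Omega_0$ and $\Omega_1$ extend jointly to $\Omega_{\mathcal M}$. So there are derivations $D_0,D_1$ of $\mathbb F_{\mathcal M}$ that obey the chain rule and restrict on the pair of subfields $(\mathbb F_{X_0},\mathbb F_{X_1})$ to $(D,0)$ and $(0,\bar D)$ respectively.

Put $\Gamma(t)=\sum_{j\le n}t^jD^jH/j!$. For $a+b\le n$, the chain rule gives
$$\partial_t^a\partial_\tau^b\,\rho(\Gamma(t),\bar\Gamma(\tau))\big|_{t=\tau=0}=D_0^aD_1^b\,\rho(H,\bar H)=0.$$
For almost all $\nu$, these are finitely many identities between meromorphic germs on $\mathcal M$. Fix such a $\nu$ with $H_\nu(q_\nu)\in U'$ and $(DH)_\nu\not\equiv0$.

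Since $M$ is generic, there are points $Z\in M$ arbitrarily near $q_\nu$ at which the coefficients of $\Gamma_\nu$ are holomorphic and $(DH)_\nu(Z)\ne0$. Evaluating the identities at $(Z,\bar Z)$ gives a curve that contradicts (D). The same argument applies to $\tilde H$. ∎

### End of the proof

Let $u$ be a nonzero component of $H-\tilde H$. Then $\delta u=0$, and $u_\nu$ vanishes to order greater than $\nu$. Apply (S) to generic lines $x\mapsto q_\nu+xw_\nu$. We may thus assume that the $u_\nu$ are nonzero germs of one variable $x$ at $0$.

Take a certificate for $\delta u=0$. List the distinct elements whose symbols occur in it as $x$, a tuple of constants $c$, and a tuple $f$ of the remaining elements, with $f_1=u$. Comparing coefficients gives finitely many fixed functions $\Theta_j(x,c,y)$ with
$$\Theta_j(x,c,f)=0,\qquad b\,dy_1=\sum_jb_j\,d_y\Theta_j(x,c,f),\qquad b\ne0. \tag{7}$$
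Each $\Theta_j$ is a convergent series in variables that stand for small elements, and a polynomial in the others. Confine the former variables to a small polydisc and set
$$S=\{(x,c,y):\ \text{all }\Theta_j=0,\ \ dy_1\in\operatorname{span}_{\mathbb C}(d_y\Theta_j)_j\}.$$
This set is definable in the o-minimal structure $\mathbb R_{\rm an}$. We use $C^1$ cell decomposition, the fibre dimension formula, and the uniform bound on the cardinality of the finite fibres of a definable family [DM].

For fixed $(x,c)$, the fibre of $S$ is a finite union of connected $C^1$ manifolds. Their tangent vectors are killed by all $d_y\Theta_j$, hence by $dy_1$. So $y_1$ takes only finitely many values on the fibre. It follows that
$$S_c=\{(x,y_1):(x,c,y)\in S\text{ for some }y_2,y_3,\dots\}$$
has real dimension at most $2$.

Therefore $\{x:(x,\epsilon)\in S_c\}$ is finite for all $\epsilon\in\mathbb C$ outside a set of real dimension at most $1$. When finite, it has at most $B$ elements, where $B$ is independent of $c$ and $\epsilon$.

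By (7), for almost all $\nu$ the graph of $u_\nu$ over a small punctured disc lies in $S_{c_\nu}$. On that disc $u_\nu$ takes every sufficiently small nonzero value at more than $\nu$ distinct points. Hence $\nu<B$ for almost all $\nu$, which is absurd. This proves Theorem B. ∎

## 6. Proof of Theorem C

This section is independent of the previous ones. On $\mathbb C^5$, with coordinates $w=(x,s_1,s_2,s_3,v)$, let
$$D=x^4\partial_{s_1}+s_1\partial_{s_2}+s_2\partial_{s_3}+x^3\partial_v.$$
Its flow $\psi_t(w)$ is polynomial in $(t,w)$. Put $g=s_1/(x(1+v))$. Then
$$b:=Dg=\frac{x^3}{1+v}-\frac{x^2s_1}{(1+v)^2},$$
$$c(t,w):=g(\psi_tw)-g(w)=\frac{tx^2\,(x(1+v)-s_1)}{(1+v)(1+v+tx^3)}.$$
Both functions are regular at the origin.

For $\varepsilon\in\{0,1\}$, the vector field $D_\varepsilon=D+\varepsilon b\,\partial_y$ on $\mathbb C^6$ has the rational flow
$$\Psi^\varepsilon_t(w,y)=(\psi_tw,\ y+\varepsilon c(t,w)).$$
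Define germs at the origin of $\mathbb C^7$ by
$$M_\varepsilon=\big\{\big(z,\Psi^\varepsilon_{i|z|^2}(\xi)\big):\ z\in\mathbb C,\ \xi\in\mathbb R^6\big\}.$$
These parametrizations are real-rational immersions, with tangent space $\mathbb C\times\mathbb R^6$ at $0$. So $M_0$ and $M_1$ are real-algebraic generic submanifolds of CR dimension one.

### The germs are not algebraically equivalent

A holomorphic germ $G$ is real-valued on $M_\varepsilon$ if and only if
$$G\big(z,\Psi^\varepsilon_{iz\chi}(\xi)\big)=\bar G\big(\chi,\Psi^\varepsilon_{-iz\chi}(\xi)\big)$$
identically in $(z,\chi,\xi)$. Setting $\chi=0$ shows that $G$ is independent of $z$ and has real coefficients. The coefficient of $z\chi$ then gives $D_\varepsilon G=0$. Conversely, every such $G$ is real on $M_\varepsilon$.

The polynomials $x$, $s_1-xv$ and $y$ are therefore real on $M_0$, and their differentials at $0$ are independent. An algebraic equivalence would give three algebraic functions with the same properties on $M_1$.

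Let $G(w,y)$ be algebraic with $D_1G=0$. The linear terms of this equation give $G_{s_2}(0)=G_{s_3}(0)=0$. Next set $s=0$ in the equation, divide by $x^3$, and set $x=0$. The restriction $G_0(v,y)$ of $G$ to $\{x=s=0\}$ then satisfies
$$(1+v)\,\partial_vG_0+\partial_yG_0=0.$$
So $G_0$ is constant on the curve $y=\log(1+v)$. If $G_y(0)\ne0$, the algebraic implicit function theorem would make $\log(1+v)$ algebraic. Hence $G_y(0)=0$, and then also $G_v(0)=0$.

Thus $dG(0)$ lies in the two-dimensional span of $dx$ and $ds_1$. No algebraic equivalence exists.

### The germs are biholomorphically equivalent

It suffices to find a convergent series $f(w)$, with real coefficients, such that $f(0)=0$ and $Df=b$. Indeed, $(w,y)\mapsto(w,y+f(w))$ then preserves $\mathbb R^6$ and conjugates $\Psi^0$ to $\Psi^1$. Its product with the identity in $z$ maps $M_0$ onto $M_1$.

Let $a_1,a_2,a_3$ be variables of weights $1,2,3$, and put
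$$\nabla=\partial_{a_1}+a_1\partial_{a_2}+a_2\partial_{a_3}.$$

**Lemma 8.** *There are a constant $C$ and polynomials $p_n\in\mathbb R[a_1,a_2,a_3]$, homogeneous of weight $n\ge1$, with coefficients bounded by $C^n/n!$, such that $p_1=a_1$ and*
$$\nabla p_n=p_{n-1},\qquad\deg p_n\le 3n/4\qquad(n\ge2).$$

*Proof.* Let $V$ be the real inner product space with orthogonal basis $a_0,a_1,a_2,a_3$, of squared norms $1,\frac13,\frac1{12},\frac1{36}$. Define $\nabla a_0=0$ and $\nabla a_j=a_{j-1}$ for $j\ge1$. Then
$$\nabla^*a_{j-1}=j(4-j)a_j,\qquad \nabla^*a_3=0,\qquad[\nabla,\nabla^*]a_j=(3-2j)a_j.$$

Homogenizing with $a_0$ identifies the space $\mathcal P_d$ of polynomials of degree at most $d$ with $\operatorname{Sym}^dV\subset V^{\otimes d}$. In the induced inner product, monomials are orthogonal and
$$\|a_1^{i_1}a_2^{i_2}a_3^{i_3}\|_d^2=\frac{i_0!\,i_1!\,i_2!\,i_3!}{d!}\prod_j\|a_j\|^{2i_j},\qquad i_0=d-i_1-i_2-i_3.$$
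It follows that $\|p\|_d$ is nonincreasing in $d$, and that the coefficients of $p$ are bounded by $12^d\|p\|_d$.

The operators $\nabla$ and $\nabla^*$ act on $\mathcal P_d$ as mutually adjoint generators of a representation of $\mathfrak{sl}_2$. Their commutator is multiplication by $3d-2n$ on polynomials of weight $n$.

*Claim.* Let $q\in\mathcal P_d$ have weight $n$, and let $\mu=3d-2n\ge1$. There are $q_0=q,q_1,\dots,q_\mu\in\mathcal P_d$, with $q_j$ of weight $n+j$, such that
$$\nabla q_j=q_{j-1},\qquad\|q_j\|_d\le\|q\|_d/j!.$$

To prove this, decompose $\mathcal P_d$ orthogonally into irreducible representations and treat each summand separately. A summand has an orthonormal basis $u_0,\dots,u_\lambda$ with
$$[\nabla,\nabla^*]u_i=(\lambda-2i)u_i,\qquad\nabla u_i=\sqrt{i(\lambda+1-i)}\,u_{i-1}.$$
For $q=u_i$ we have $\lambda=\mu+2i$. Take
$$q_j=u_{i+j}\Big/\prod_{l=1}^j\sqrt{(i+l)(\mu+i+1-l)}.$$
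For $j\le\mu$ the denominator is at least $j!$, which proves the claim.

We now construct the $p_n$ in blocks. Put
$$n_0=1,\qquad d_k=\lceil3n_k/4\rceil,\qquad n_{k+1}=n_k+(3d_k-2n_k)\ge\tfrac54n_k.$$
Given $p_{n_k}\in\mathcal P_{d_k}$, the claim produces $p_n\in\mathcal P_{d_k}$ for $n_k<n\le n_{k+1}$. For these $n$,
$$\deg p_n\le d_k\le\tfrac34(n_k+1)\le\tfrac34n$$
and
$$n!\,\|p_n\|_{d_k}\le\binom n{n_k}\,n_k!\,\|p_{n_k}\|_{d_k}\le2^n\,n_k!\,\|p_{n_k}\|_{d_k}.$$
Induction and the monotonicity of the norms give
$$n_k!\,\|p_{n_k}\|_{d_k}\le2^{n_1+\dots+n_k}\le2^{5n_k}.$$
Hence $n!\,\|p_n\|_{d_k}\le64^n$, and we may take $C=12\cdot64$. ∎

Substitute $a_1=s_1/x$, $a_2=x^2s_2$ and $a_3=x^5s_3$. On functions of $(a,v)$, the field $D$ acts as $x^3(\nabla+\partial_v)$. Define
$$f=\log(1+v)-\sum_{n\ge2}\frac{(n-1)!}{(1+v)^n}\;p_n\!\left(\frac{s_1}x,\,x^2s_2,\,x^5s_3\right).$$

A monomial $a^I$ of weight $n$ and degree $l$ becomes $x^{3n-4l}s^I$. When $l\le3n/4$, this is an ordinary monomial of total degree $3n-3l\ge3n/4$. Each $p_n$ has at most $(n+1)^2$ terms. By the coefficient bound in Lemma 8, the series converges normally near $0$. Its sum has real coefficients and vanishes at $0$.

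Finally, applying $D$ gives a telescoping sum:
$$Df=\frac{x^3}{1+v}-x^3\sum_{n\ge2}\left(\frac{(n-1)!\,p_{n-1}}{(1+v)^n}-\frac{n!\,p_n}{(1+v)^{n+1}}\right)=\frac{x^3}{1+v}-\frac{x^3p_1}{(1+v)^2}=b.$$
This proves Theorem C. ∎
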